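\documentclass[12pt,twoside]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\db}{\hfill\rule{.09in}{.10in}\medskip}

\begin{document}

\title{Bieberbach polynomials on quasidisks\\ and Mergelyan's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on every quasidisk the uniform error of the Bieberbach
polynomials is at most $C\log^2 n$ times the error of best polynomial
approximation of the conformal mapping. The order of this factor is
optimal in the class of quasidisks. It follows that the error is
$O(n^{-1+\varepsilon})$ for every smooth boundary, as conjectured by
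Mergelyan in 1951. We also find the sharp exponent of convergence for
$K$-quasidisks and the sharp pointwise bound for their Bergman
polynomials. The Julia polynomials, in contrast, can converge arbitrarily
slowly in smooth domains.
\\ \\
{\bf 2020 MSC.} Primary 30C40, 30E10; Secondary 30C62, 41A10, 42C05.
\end{abstract}

\section{Extremal polynomials and best approximation of the conformal mapping}

Fix a point $\zeta$ in a bounded Jordan domain $G$ with boundary $L$, and
let $\phi$ map $G$ conformally onto a disk $D_R=\{|w|<R\}$ so that
$\phi(\zeta)=0$ and $\phi'(\zeta)=1$. We write $\cP_n$ for the polynomials
of degree at most $n$, $\|\cdot\|_\infty$ for the supremum norm on $G$, and
\[
E_n(\phi):=\min_{P\in\cP_n}\|\phi-P\|_\infty .
\]
Among the analytic functions with its normalization, $\phi$ minimizes the
area of the image. For rectifiable $L$ it also minimizes the length of the
image of $L$. Each principle gives polynomial approximants that can be
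computed without knowing $\phi$. The {\it Bieberbach polynomial} $B_n$
\cite{Bi} minimizes
\[
\int_G|P'|^2\,dA,\qquad P\in\cP_n,\quad P(\zeta)=0,\quad P'(\zeta)=1 .
\]
The {\it Julia polynomials} of Keldysh and Lavrentiev \cite{KL} are the
minimizers $Q_{n,p}$ of $\int_L|Q|^p|dz|$ among $Q\in\cP_n$ with
$Q(\zeta)=1$. For $p\in\N$ they give the approximants
$J_{n,p}(z):=\int_\zeta^zQ_{n,p}^p(t)\,dt$. The basic question for both
methods is how fast they converge on $\overline G$, and how much they lose
against $E_n(\phi)$.

Pritsker \cite{Pr} proved that $J_{n,p}\to\phi$ uniformly in every Smirnov
domain. For piecewise analytic $L$ he obtained rates for a variant of
$J_{n,p}$, which coincides with it when $p=2$. The uniform convergence of
$B_n$ was first proved by Keldysh \cite{Ke}, for curves of bounded
curvature. He also found a starlike domain where it fails (see \cite{AP}).
Convergence was later established for Lipschitz domains by Simonenko
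\cite{Si} and for quasidisks by Andrievskii \cite{An83}. For smooth curves,
that is, curves with a continuously turning tangent, Mergelyan \cite{Me}
proved the following.

\medskip
\noindent{\bf Theorem M} {\it If $L$ is smooth, then
$\|\phi-B_n\|_\infty=O(n^{-1/2+\varepsilon})$ for every $\varepsilon>0$.}
\medskip

He conjectured that $1/2$ can be replaced by $1$. This is known under
additional hypotheses on $L$, see Suetin \cite{Su} and Israfilov
\cite{Is}. The general case is presented as an open problem in the survey
of Aptekarev \cite{Ap}. The usual method estimates $\phi'-B_n'$ in
$L^2(G)$ and then passes to the uniform norm. The $L^2$ norm adds up the
errors made along $n$ pieces of the boundary, so this can cost a factor
$\sqrt n$. Our main result shows that the true loss is only logarithmic.

A {\it $K$-quasidisk} is the image of a disk under a $K$-quasiconformal
homeomorphism of $\C$. Its boundary need not be rectifiable.

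\begin{theorem}\label{thm1.1}
Let $G$ be a $K$-quasidisk, and let $\dist(\zeta,L)\ge b\diam G$, $b>0$.
Then
\begin{equation}\label{1.1}
\|\phi-B_n\|_\infty\le C_1\,E_n(\phi)\log^2n,\qquad n\ge2,
\end{equation}
where $C_1$ depends only on $K$ and $b$.
\end{theorem}

Mergelyan's conjecture and other explicit rates are deduced in Section 2.
The theorem rests on new estimates for the Bergman polynomials $p_n$, which
are orthonormal with respect to area on $G$. Put
\[
K_n(z,t):=\sum_{k=0}^{n-1}p_k(z)\overline{p_k(t)},
\]
so that $B_n'=K_n(\cdot,\zeta)/K_n(\zeta,\zeta)$. Let $\Phi$ map
$\Omega:=\overline\C\setminus\overline G$ conformally onto $\{|w|>1\}$
with $\Phi(\infty)=\infty$, and set
\[
L_n:=\{z:|\Phi(z)|=1+1/n\},\qquad \rho_n(z):=\dist(z,L_n).
\]

\begin{theorem}\label{thm1.2}
If $G$ is a $K$-quasidisk, then for all $z\in\overline G$ and $n\ge2$
\begin{equation}\label{1.2}
|p_n(z)|\le\frac{C_2}{\sqrt n\,\rho_n(z)}
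\end{equation}
and
\begin{equation}\label{1.3}
\int_G|K_n(z,t)|\,\frac{dA(t)}{\rho_n(t)}\le\frac{C_2\log n}{\rho_n(z)},
\end{equation}
where $C_2$ depends only on $K$.
\end{theorem}

For $z\in L$, Andrievskii \cite{An16} proved that
$|p_n(z)|\le C/\rho_n(z)$, and that $|p_n(z)|\ge c/(\sqrt n\,\rho_n(z))$
for infinitely many $n$. His results also allow weights. For the area
measure, \eqref{1.2} closes the gap between these bounds, and it is sharp
at every boundary point of every quasidisk.

The Taylor sums in a disk lose at most a factor $C\log n$ against best
approximation. The second logarithm in \eqref{1.1} is nevertheless
necessary.

\begin{theorem}\label{thm1.3}
There are absolute constants $K_0,C_3,c>0$ with the following property.
For every sufficiently large $n$ there is a $K_0$-quasidisk $G$ such that
$D_{1/2}\subset G\subset D_2$ and, for $\zeta=0$,
\[
E_n(\phi)\le\frac{C_3}{n},\qquad \|\phi-B_n\|_\infty\ge c\,\frac{\log^2n}{n}.
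\]
\end{theorem}

The domain here depends on $n$. Thus \eqref{1.1} is sharp as a uniform
estimate over the class with $K=K_0$ and $b=1/8$, while a particular domain
may admit a smaller factor.

\section{Rates of convergence in quasidisks and smooth domains}

The rate is governed by the modulus of continuity of the conformal welding
of $L$. Define
\[
\omega_n:=\max\{|\phi(z)-\phi(t)|:\ z,t\in L,\ |\Phi(z)-\Phi(t)|\le1/n\}.
\]

\begin{theorem}\label{thm2.1}
If $G$ is a $K$-quasidisk, then
\begin{equation}\label{2.1}
\|\phi-B_n\|_\infty\le C_4\,\omega_n\log^2n\le C_5\,n^{-1/K^2}\log^2n,
\end{equation}
with constants independent of $n\ge2$. For every $K>1$ the exponent
$1/K^2$ is best possible.
\end{theorem}

The earlier general estimate was $O(n^{-\gamma})$ for $\gamma<1/(2K^2)$,
by Andrievskii \cite{An83} and Leclerc \cite{Le}. The next theorem settles
Mergelyan's conjecture.

\begin{theorem}\label{thm2.2}
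If $L$ is smooth, then for every $\varepsilon>0$
\[
\|\phi-B_n\|_\infty=O(n^{-1+\varepsilon}).
\]
More generally, let $L$ consist of finitely many smooth arcs that meet
without cusps, and let $\lambda\pi$ be the smallest exterior angle. Then
$\|\phi-B_n\|_\infty=O(n^{-\gamma})$ for every
\[
\gamma<\min\left(1,\frac{\lambda}{2-\lambda}\right).
\]
\end{theorem}

Gaier \cite{Ga88} proved the second statement for
$\gamma<\min(1/2,\lambda/(2-\lambda))$. For piecewise analytic curves,
Andrievskii and Gaier \cite{AG} obtained the more precise bound
$O(n^{-\lambda/(2-\lambda)}\sqrt{\log n})$.

One may ask whether the Julia polynomials, which converge in all Smirnov
domains, satisfy anything like \eqref{1.1}. They do not, and no rate at
all holds for them in the class of smooth domains.

\begin{theorem}\label{thm2.3}
Let $p\in\N$, and let $\varepsilon_n>0$ tend to zero. There is a starlike
domain $G\supset D_1$ with smooth boundary such that, for $\zeta=0$ and any
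choice of the minimizers $Q_{n,p}$,
\[
\limsup_{n\to\infty}\ \varepsilon_n^{-1}\max_{|z|\le1/2}|\phi(z)-J_{n,p}(z)|=\infty .
\]
\end{theorem}

The reason is that fine oscillations of $L$ change arclength by a definite
factor, while they hardly change $\phi$.

\section{Proofs}

\subsection{Proofs of the results from Section 1}

Until the proof of Theorem \ref{thm1.3}, the constants $C,c>0$ depend only
on $K$, $b$ and any indicated parameters, and $x\asymp y$ means
$cy\le x\le Cy$. Integrals with no indicated measure are taken with respect
to area. We scale $G$ so that $R=1$. Then
$\dist(\zeta,L)\asymp\diam G\asymp1$.

Let $G=F(D_1)$, where $F$ is $K$-quasiconformal. After increasing $K$ in a
way that depends on $b$, we may assume that $F(0)=\zeta$. (In Theorem
\ref{thm1.2} we simply take $\zeta=F(0)$.) Let $\Psi:=\Phi^{-1}$.
Reflecting $\phi\circ F$ and $F^{-1}\circ\Psi$ in the unit circle $\T$, we
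extend $\phi$ and $\Phi$ to quasiconformal homeomorphisms of $\C$, with
$\Phi(\zeta)=0$. We use the following standard facts \cite[Chap. 3]{AIM}.
The curve $L$ has zero area. If $f$ is one of $\phi$, $\Phi$,
$\phi\circ\Psi$ or their inverses, then $f\in W^{1,p}_{\rm loc}$ for some
$p>2$, $\int_S|\nabla f|^2\le C\,{\rm area}\,f(S)$ for Borel sets $S$, and
\begin{equation}\label{3.1}
\left|\frac{f(z_2)-f(z_1)}{f(z_3)-f(z_1)}\right|\le
\eta\left(\left|\frac{z_2-z_1}{z_3-z_1}\right|\right),\qquad
\eta(x):=C\max(x^\kappa,x^{1/\kappa}),
\end{equation}
for a constant $\kappa\ge1$. In particular, if $z\in\overline G$ and
$r\le C$, then the disk $D(z,r)$ contains a disk of radius $cr$ lying in
$G$.

Write $\rho:=\rho_n$, $d:=\dist(\cdot,L)$ and $\tau:=1+1/n-|\Phi|$. The
function $\rho$ is $1$-Lipschitz, and $d\le\rho_{2n}\asymp\rho\le C$ on
$\overline G$. Applying \eqref{3.1} with a nearest point of $L_n$ or of
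$\Phi(L_n)$, we get for $z\in\overline G$ and $t\in\C$
\begin{equation}\label{3.2}
\frac{|t-z|}{\rho(z)}\le\eta\left(\frac{|\Phi(t)-\Phi(z)|}{\tau(z)}\right),\qquad
\frac{|\Phi(t)-\Phi(z)|}{\tau(z)}\le\eta\left(\frac{|t-z|}{\rho(z)}\right).
\end{equation}
For $z\in L$ put $W_z(t):=1+|t-z|/\rho(z)$. If $t\in\overline G$, then
$\tau(t)\ge\tau(z)$, and \eqref{3.2} gives
$|t-z|/\rho(t)\le\eta(\eta(|t-z|/\rho(z)))$. Hence
\begin{equation}\label{3.3}
\rho(z)/\rho(t)\le C\,W_z(t)^{\kappa^2},\qquad z\in L,\ t\in\overline G.
\end{equation}

The {\it cells of order $k\in\N$} are the sets
\[
S_j:=\Psi\big(\{re^{i\theta}:|r-1|\le1/k,\ |\theta-2\pi j/k|\le\pi/k\}\big),
\qquad j=1,\dots,k,
\]
with centers $z_j:=\Psi(e^{2\pi ij/k})$. By \eqref{3.2} and \eqref{3.3},
$S_j\subset D(z_j,C\rho_k(z_j))$ and $\rho_k\asymp\rho_k(z_j)$ on
$S_j\cap\overline G$. Except in the first lemma, all cells have order $n$.
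Finally, for $z\in L$ let
\[
G(z,s):=\{t\in G:|\Phi(t)-\Phi(z)|<s\}.
\]

\begin{lemma}\label{lem3.1}
{\rm(a)} If $z\in L$ and $s\ge1/n$, then $\int_{G(z,s)}\rho^{-2}\le Cns$.

{\rm(b)} Let $\mu_z$ be the harmonic measure of $G$ at $z\in G$, and let
\[
k_z(t):=\frac1{z-t}-\int_L\frac{d\mu_z(\xi)}{\xi-t}.
\]
Then $\int_G|k_z|/\rho\le C\log n$ for $n\ge2$.
\end{lemma}

\noindent{\bf Proof.} Let $\Lambda_k:=\{t\in G:|\Phi(t)|\ge1-1/k\}$. For
$t\in G$, let $k(t)$ be the largest $k=2^i\le n$ such that
$t\in\Lambda_k$. Either $k(t)>n/2$, or $1-|\Phi(t)|>1/(2k(t))$, and in the
latter case $\rho_{k(t)}(t)\le Cd(t)$ by \eqref{3.1}. In both cases
$\rho_{k(t)}(t)\le C\rho(t)$.

(a) On $G(z,s)$ we have $k(t)\ge1/(2s)$. For each such $k$, this set meets
at most $Cks$ cells of order $k$, and $\int_{S_j\cap G}\rho_k^{-2}\le C$.
It remains to sum over $k=2^i\le n$.

(b) It suffices to show that $\int_{\Lambda_k}|k_z|/\rho_k\le C$ for every
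$k$. The integral of $|k_z|$ over any disk of radius $r$ is at most
$4\pi r$, so each cell contributes at most $C$. Put $a:=\phi(z)$. If
$\dist(a,\phi(S_j))<\diam\phi(S_j)$, then $|\Phi(z)-\Phi(z_j)|\le C/k$ by
\eqref{3.1}. So there are at most $C$ such cells.

For the other cells, note that $k_z$ is $2\partial_t$ of the Green function
of $G$ with pole at $z$. Therefore, for $t\in S_j\cap G$,
\[
|k_z(t)|=\frac{(1-|a|^2)|\phi'(t)|}{|\phi(t)-a||1-\bar a\phi(t)|}
\le4|\phi'(t)|\min_{w\in I_j}\frac{1-|a|^2}{|w-a|^2},
\]
where $I_j$ is the arc $\phi(S_j\cap L)$. The Cauchy--Schwarz inequality
and \eqref{3.1} give
$\int_{S_j\cap G}|\phi'|/\rho_k\le C\diam\phi(S_j)\le C|I_j|$. The total
contribution of these cells is thus at most a constant times the integral
of the Poisson kernel over $\T$.\db

The next lemma collects polynomial inequalities of a familiar kind. Part
(a) uses Dzjadyk's kernels, as in \cite{An16}. We include the proofs for
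completeness.

\begin{lemma}\label{lem3.2}
{\rm(a)} Fix an integer $m\ge\kappa^2+2$. For each $z\in L$ there is
$N_z\in\cP_n$ such that $N_z(z)=1$ and $|N_z|\asymp W_z^{-m}$ on
$\{|\Phi|\le1+1/n\}$. On this set, $\sum_{j=1}^n|N_{z_j}|\le C$.

{\rm(b)} Let $P\in\cP_n$, $z\in L$ and $s\ge0$. If $|P|\le W_z^s$ on
$\overline G$, then $|P|\le C(s,M)$ on $D(z,M\rho(z))$.

{\rm(c)} Let $q\in\cP_n$ and $X:=\|\rho q\|_\infty$. Then
$|q|\le CX/\rho(z)$ on $D(z,\rho(z)/4)$ for all $z\in\overline G$. There
is a disk $D(a,r)\subset G$ on which $\rho\asymp r$ and $|q|\ge cX/r$. In
particular, $X\le C\int_G|q|/\rho$.

{\rm(d)} For $q\in\cP_n$ we have
$\sum_{j=1}^n\rho(z_j)\max_{S_j}|q|\le C\int_G|q|/\rho$.
\end{lemma}

\noindent{\bf Proof.} (a) Let $M\ge m$ be a large constant. If $n\le M$,
take $N_z=1$. Otherwise put $\xi_\theta:=\Psi((1+M/n)\Phi(z)e^{i\theta})$
and $J(\theta):=(2\pi)^{-1}\sum_k\chi(km/n)e^{ik\theta}$, where
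$\chi\in C_c^\infty(-1,1)$ and $\chi(0)=1$. Then $J$ has integral $1$, and
$|J(\theta)|\le Cn(1+n|\theta|)^{-\kappa-2}$ for $|\theta|\le\pi$. The
coefficient of $w^{-k-1}$ in $1/(\Psi(w)-t)$ is a polynomial of degree $k$
in $t$. Hence
\[
Q(t):=\int_{-\pi}^\pi\frac{J(\theta)\,d\theta}{\xi_\theta-t},\qquad|\Phi(t)|\le1+1/n,
\]
is a polynomial of degree at most $n/m$. By \eqref{3.1},
\begin{align*}
|(\xi_0-t)Q(t)-1|&\le\int_{-\pi}^\pi|J(\theta)|
\left|\frac{\xi_0-\xi_\theta}{t-\xi_\theta}\right|d\theta\\
&\le\int_{-\pi}^\pi|J(\theta)|\,\eta\Big(\frac{2n|\theta|}{M-1}\Big)d\theta
\le CM^{-1/\kappa}.
\end{align*}
Fix $M$ so that this is at most $1/2$. Since
$\rho(z)\asymp|\xi_0-z|\le\eta(2)|\xi_0-t|$, we have
$|\xi_0-t|\asymp\rho(z)W_z(t)$. So we can take $N_z:=(Q/Q(z))^m$. The last
assertion holds because $|N_z|\le C(1+n|\Phi-\Phi(z)|)^{-2}$, by
\eqref{3.2} and $m\ge2\kappa$.

(b) The function $\sigma:=1-\Phi(z)/\Phi$ has positive real part in
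$\Omega$, and $W_z\le C|1+n\sigma|^\kappa$ on $L$ by \eqref{3.2}. The
maximum principle gives $|P|\le C|\Phi|^n|1+n\sigma|^{s\kappa}$ in
$\Omega$. Now use that $|\Phi-\Phi(z)|\le\eta(M)/n$ on $D(z,M\rho(z))$.

(c) The first assertion is clear if $d(z)\ge\rho(z)/4$. Otherwise apply
\eqref{3.3} and (b) at the point of $L$ nearest to $z$. Next, choose $z$
with $\rho(z)|q(z)|=X$. Cauchy's estimate shows that
$|q|\ge X/(2\rho(z))$ on $D(z,c\rho(z))$. This disk contains a disk of
comparable radius lying in $G$.

(d) Part (c) for the degree $2n$ gives
$X_j:=\|\rho qN_{z_j}\|_\infty\le C\int_G|qN_{z_j}|/\rho$. By (a) and
\eqref{3.3}, $\rho(z_j)|q|\le CX_jW_{z_j}^{m+\kappa^2}$ on $\overline G$.
Thus $\rho(z_j)\max_{S_j}|q|\le CX_j$ by (b). Sum over $j$ and use (a).\db

The following lemma is the heart of the paper. We test orthogonality
against multipliers that are analytic in $\Omega$ and have nonnegative real
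part, and we average the resulting inequalities over many scales. Such
multipliers are familiar from the Helson--Szeg\H{o} theorem \cite{HS}.
Weighted $L^2$ estimates play a similar role in Nitsche's maximum norm
analysis of finite elements \cite{Ni}.

\begin{lemma}\label{lem3.3}
Let $n\ge2$, $q\in\cP_n$ and $g\in L^\infty(G)$. Suppose that $q-g$ is
orthogonal to $\cP_{n-1}$ in $L^2(G)$, and put
$\beta:=\int_Gq\,\overline{(q-g)}$. Then
\[
\|\rho q\|_\infty\le C\left(\|\rho g\|_\infty\log n+\sqrt{|\beta|/n}\right).
\]
\end{lemma}

\noindent{\bf Proof.} Denote the left side by $X$ and the expression in
parentheses by $Y$. We may assume that $Y\le X$. The function
\[
U(z):=\frac1\pi\int_G\frac{\overline{q(t)-g(t)}}{z-t}\,dA(t)
\]
is continuous in $\C$, belongs to $W^{1,2}_{\rm loc}$ and is analytic in
$\Omega$. In $G$ we have $\bar\partial U=\overline{q-g}$. By orthogonality,
\begin{equation}\label{3.4}
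q(z)U(z)=\frac{\beta}{\pi z}+O(z^{-2}),\qquad z\to\infty .
\end{equation}

{\it Step 1: reduction to one boundary point.} Let $z_0\in L$ be a point
where $|U|$ attains its maximum over $L$. The part of $U$ that comes from
$q$ is harmonic in $G$. Therefore
\[
U(z)-\int_LU\,d\mu_z=-\frac1\pi\int_G\bar g\,k_z,\qquad z\in G,
\]
and Lemma \ref{lem3.1}(b) gives $\|U\|_\infty\le|U(z_0)|+CY$. Take the disk
$D(a,r)$ of Lemma \ref{lem3.2}(c). Let $\chi\ge0$ be a smooth function
supported in it and radial about $a$, with $\int\chi=1$ and
$\int|\nabla\chi|\le C/r$. Then
$\overline{q(a)}=\int\chi\bar g-\int U\bar\partial\chi$, so that
\begin{equation}\label{3.5}
X\le C(\|U\|_\infty+Y)\le C(|U(z_0)|+Y).
\end{equation}

Since $(1-N_{z_0}(t))/(z_0-t)$ belongs to $\cP_{n-1}$, we may insert the
factor $N_{z_0}(t)$ in the integral for $U(z_0)$. By \eqref{3.3},
\[
|U(z_0)|\le\frac1\pi\int_G\frac{|q-g||N_{z_0}|}{|t-z_0|}\,dA(t),\qquad
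\frac{|N_{z_0}|}{\rho}\le\frac{C}{\rho(z_0)W_{z_0}^2}.
\]
Hence $g$ contributes at most $CY$, and $q$ contributes at most $CX$. It
follows that
\begin{equation}\label{3.6}
\|U\|_\infty\le CX .
\end{equation}
Moreover, outside the annulus
$\varepsilon<|t-z_0|/\rho(z_0)<1/\varepsilon$ the contribution of $q$ is at
most $C\varepsilon X$. On the annulus we use the Cauchy--Schwarz
inequality. Put
\[
e(s):=\|q\|_{L^2(G(z_0,s))}.
\]
Fixing a small $\varepsilon$, we obtain from \eqref{3.5} and \eqref{3.2} a
constant $M\ge1$ such that
\begin{equation}\label{3.7}
X\le C\big(e(M/n)+Y\big).
\end{equation}

{\it Step 2: a local energy inequality.} Let $w_0:=\Phi(z_0)$. Define
$\sigma:=1-w_0/\Phi$ in $\overline\Omega$ and $\sigma:=1-w_0\overline\Phi$
in $G$. This is a Lipschitz function of $\Phi$ with
${\rm Re}\,\sigma\ge0$, and $|\sigma|=|\Phi-w_0|$ in $G$. For
$\delta\ge1/n$ put $H:=\delta/(\delta+\sigma)$. Then $H$ is continuous,
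belongs to $W^{1,2}_{\rm loc}$ and is analytic in $\Omega$. Integrating
$\bar\partial(HqU)$ over a large disk and using \eqref{3.4}, we find
\begin{equation}\label{3.8}
\int_GH|q|^2=\beta H(\infty)+\int_GHq\bar g-\int_GqU\,\bar\partial H .
\end{equation}
We have ${\rm Re}\,H\ge|H|^2$, and $|H|\ge1/2$ on $G(z_0,\delta)$. Thus the
real part of the left side is at least $e(\delta)^2/4$. On the right,
$|\beta H(\infty)|\le n\delta Y^2$. Split $G$ into $G(z_0,\delta)$ and the
sets $G(z_0,2^j\delta)\setminus G(z_0,2^{j-1}\delta)$, $j\ge1$. At most
$C\log n$ of them are nonempty, and $|H|\le C2^{-j}$ on the $j$th one.
Lemma \ref{lem3.1}(a) gives $\int_G|H|\rho^{-2}\le Cn\delta\log n$, so the
second term is at most $Cn\delta XY$. Using \eqref{3.6} in the third term,
we arrive at
\begin{equation}\label{3.9}
e(\delta)^2\le Cn\delta XY+CX\,I(\delta),\qquad
I(\delta):=\int_G\frac{\delta\,|q||\nabla\Phi|}{(\delta+|\sigma|)^2}.
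\end{equation}

Let $e^*(\delta):=\sup_{s\ge\delta}e(s)\sqrt{\delta/s}$, which is finite.
Since $\int_{G(z_0,s)}|\nabla\Phi|^2\le Cs^2$, the same splitting gives
\[
I(\delta)\le C\sum_{j\ge0}2^{-j}e(2^j\delta)\le Ce^*(\delta).
\]
Apply \eqref{3.9} with $s\ge\delta$ in place of $\delta$, multiply by
$\delta/s$, and use $e^*(s)\le\sqrt{s/\delta}\,e^*(\delta)$. This yields
$e^*(\delta)^2\le Cn\delta XY+CXe^*(\delta)$, whence
\begin{equation}\label{3.10}
e^*(\delta)\le C\big(X+\sqrt{n\delta XY}\big),\qquad\delta\ge1/n .
\end{equation}

{\it Step 3: averaging over scales.} Let $\delta_i:=2^iM/n$ and
$\ell\in\N$. The sum $\sum_{i=1}^\ell\delta_i(\delta_i+x)^{-2}$ is at most
$C/(\delta_0+x)$ for $0\le x<\delta_\ell$, and at most
$C\delta_\ell(\delta_\ell+x)^{-2}$ for $x\ge\delta_\ell$. Consequently,
\begin{align*}
\sum_{i=1}^\ell I(\delta_i)&\le Ce(\delta_\ell)
\left(\int_{|w-w_0|<\delta_\ell}\frac{dA(w)}{(\delta_0+|w-w_0|)^2}\right)^{1/2}
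+CI(\delta_\ell)\\
&\le C\sqrt\ell\,e^*(\delta_\ell).
\end{align*}
Sum \eqref{3.9} over $\delta=\delta_1,\dots,\delta_\ell$. The left side is
at least $\ell\,e(M/n)^2$. In view of \eqref{3.7}, \eqref{3.10} and
$Y\le X$, we obtain
\[
X^2\le C\ell^{-1/2}X^2+C(\ell)X^{3/2}Y^{1/2},
\]
where the first constant is independent of $\ell$. Choosing $\ell$ with
$C\ell^{-1/2}\le1/2$, we conclude that $X\le CY$.\db

\noindent{\bf Proof of Theorem \ref{thm1.2}.} Lemma \ref{lem3.3} with
$q=p_n$, $g=0$ and $\beta=1$ gives \eqref{1.2}. If $|g|\le1/\rho$ and
$q(z)=\int_GK_n(z,t)g(t)\,dA(t)$, then $\beta=0$, and the lemma gives
$\rho(z)|q(z)|\le C\log n$. The supremum over $g$ yields \eqref{1.3}.\db

\noindent{\bf Proof of Theorem \ref{thm1.1}.} Let $P\in\cP_n$ be the best
approximant to $\phi$. Put $u:=\phi-P$ and $E:=E_n(\phi)\le1$. We claim
that
\begin{equation}\label{3.11}
\left|\int_Gu'\bar q\right|\le CE\int_G\frac{|q|}{\rho},\qquad q\in\cP_n .
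\end{equation}
Since $L$ may have infinite length, we cannot use Green's formula on $L$.
We use instead that $|\phi|=1$ there.

Let $\chi:=\max(0,1-Md/\rho)$ in $G$. By \eqref{3.1} and \eqref{3.2}, we
can fix $M$ so that $|\phi|\ge1/2$ and $|\Phi|\ge1-1/n$ on the support of
$\chi$. This support is then covered by the cells. We have
$|\nabla\chi|\le C/\rho$, and $(1-\chi)|u'|\le CE/\rho$ because
$|u'|\le E/d$. Also $\chi|P'|\le C/\rho$, by Lemma \ref{lem3.2}(b) and
Cauchy's estimate.

The function $v:=|\phi|^2-|P|^2$ satisfies $|v|\le3E$ and
$\partial v=u'\bar\phi+P'\bar u$ in $G$. Let $v_0$ be the truncation of
$1-|P|^2$ at the levels $\pm3E$, defined in all of $\C$. Then $v-v_0$ lies
in $W^{1,2}(G)\cap C(\overline G)$ and vanishes on $L$, so it belongs to
$W^{1,2}_0(G)$. As $\bar q/\bar\phi$ is antianalytic on the support of
$\chi$, integration by parts gives
\[
\int_Gu'\bar q=\int_G(1-\chi)u'\bar q+\int_G\frac{\bar q}{\bar\phi}
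\Big(\chi\,\partial v_0-(v-v_0)\,\partial\chi-\chi P'\bar u\Big).
\]
All terms except the one with $\partial v_0$ are bounded by the right side
of \eqref{3.11}. By Lemma \ref{lem3.2}(d), it remains to prove that
\begin{equation}\label{3.12}
\int_{S_j}|\partial v_0|\le CE\rho(z_j).
\end{equation}

Take $D=D(z_j,r)\supset S_j$ with $r\asymp\rho(z_j)$, and write $kD$ for
$D(z_j,kr)$. Let $\Delta$ be the supremum of $|\phi-\phi(z_j)|$ over
$G\cap D$. By \eqref{3.1},
$|P-\phi(z_j)|\le C(\Delta+E)W_{z_j}^\kappa$ on $\overline G$. Lemma
\ref{lem3.2}(b) shows that $|P|\le C$ and $|P'|\le C(\Delta+E)/r$ on $8D$.
Since $|\partial v_0|\le|PP'|$, this proves \eqref{3.12} if
$\Delta\le4E$.

Suppose that $\Delta>4E$. Then $E<1/2$, so $\sup_D|P|\ge1/2$, and also
$\sup_D|P'|\ge\Delta/(2r)$. Thus both $f=P$ and $f=P'$ satisfy
$\sup_{8D}|f|\le C\sup_D|f|$. By Jensen's formula and the
Borel--Carath\'eodory inequality,
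$f'(z)/f(z)=\sum_i(z-a_i)^{-1}+O(1/r)$ in $2D$, with at most $C$ terms.
Hence $\int_{2D}|f'/f|\le Cr$. The unimodular function
$\nu:=P\overline{P'}/|PP'|$ belongs to $W^{1,1}_{\rm loc}$, and almost
everywhere
\[
|\partial v_0|=-\nu\,\partial v_0,\qquad|\partial\nu|\le|P'/P|+|P''/P'|.
\]
Let $0\le\psi\le1$ be a smooth function supported in $2D$, equal to $1$ on
$D$, with $|\nabla\psi|\le C/r$. Then
\[
\int\psi|\partial v_0|=\int v_0\,\partial(\psi\nu)\le CEr .
\]
This proves \eqref{3.12}, and with it \eqref{3.11}.

The Bergman kernel of $G$ at $\zeta$ is $\phi'/(\pi R^2)$. So the
orthogonal projection of $\phi'$ onto $\cP_{n-1}$ is $c_nB_n'$, where
\begin{equation}\label{3.13}
\pi R^2/{\rm area}\,G\le c_n:=\pi R^2K_n(\zeta,\zeta)\le1 .
\end{equation}
The projection of $u'$ is $Q:=c_nB_n'-P'$. Using \eqref{3.11} with
$q=K_n(\cdot,z)$, and then \eqref{1.3}, we get
\[
\|\rho Q\|_\infty\le CE\log n .
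\]
Given $z\in G$, we move along the segment $[0,\Phi(z)]$ in steps of length
at most $c\tau$. By \eqref{3.2}, this gives points
$\zeta=t_0,t_1,\dots,t_k=z$ of $G$ with $k\le C\log n$ and
$|t_{i+1}-t_i|<\rho(t_i)/4$. Integrating $Q$ along the polygonal line
through them and using Lemma \ref{lem3.2}(c), we find that
\[
|c_nB_n(z)-P(z)+P(\zeta)|\le CE\log^2n .
\]
Since $|P(\zeta)|\le E$, we have $\|\phi-c_nB_n\|_\infty\le CE\log^2n$.
Finally, $|1-c_n|=|u'(\zeta)-Q(\zeta)|\le CE\log n$, and $c_n\ge c$ by
\eqref{3.13}. This proves \eqref{1.1}.\db

\noindent{\bf Proof of Theorem \ref{thm1.3}.} Let
$N:=\lfloor n^\alpha\rfloor$ and $M:=N^2$, where the small absolute
constant $\alpha>0$ is chosen at the end. We write $O^*(x)$ for a quantity
bounded by $CN^Cx$ for large $n$, with $C$ independent of $\alpha$. A
quantity is {\it negligible} if it is $O(n^{-k})$ for every $k$.

{\it Step 1: the domain.} The domain $G_0:=\{|z^n-1|<2\}$ contains $D_1$.
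It is mapped conformally onto $D_R$, $R^n=3/2$, by
\[
\phi_0(z):=z\,e^{\Theta(z^n)/n},\qquad\Theta(x):=-\log(1+x/3).
\]
Put
\[
s(z):=\big(1-(1-1/N)z\big)^{1/2},\qquad f(z):=z\,s(z)^{1/n},\qquad
\varrho:=1+\frac1{2N}.
\]
For $|z|\le\varrho$ we have $f(z)=z+O(n^{-1}\log N)$ and
$f'(z)=1+O(N/n)$, so $f$ is univalent there. Let $G:=f(G_0)$. Then
$D_{1/2}\subset G\subset D_2$ and $\phi=\phi_0\circ f^{-1}$. The derivative
$(\phi^{-1})'(w)=(1-w^n/3)^{-1}(1+o(1))$ stays in a fixed compact subset of
the open right half-plane. Hence $\phi^{-1}$ is bi-Lipschitz with absolute
constants, and $G$ is a $K_0$-quasidisk.

For $1\le j\le N$, the function $(f^{-1})^j$ is analytic and bounded by $2$
in $\{|z|<1+1/(3N)\}$. Its Taylor polynomial of degree $n$ therefore
approximates it on $\overline G$, together with the derivative, with
negligible error. As $|\phi_0(z)-z|\le C/n$ in $G_0$, we get
$E_n(\phi)\le C_3/n$.

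Consider the Hilbert space of analytic functions in $G_0$ that vanish at
$0$, with the inner product $[u,v]:=\pi^{-1}\int_{G_0}u'\overline{v'}$ and
norm $\|\cdot\|$. Let $V:=\{P\circ f:P\in\cP_n,\ P(0)=0\}$, and let $\Pi$
be the orthogonal projection onto $V^\perp$. We have just seen that
$\|\Pi z^j\|$ is negligible for $1\le j\le N$. Also
$\Pi\phi_0=(\phi-c_nB_n)\circ f$, with $c_n$ as in \eqref{3.13}. Expanding
in the orthogonal basis $\{\phi_0^j\}$, we obtain
\[
(\phi-B_n)\circ\phi^{-1}(w)=c_n^{-1}\sum_{j\ge2}a_jw^j,\qquad
a_j:=\frac{[\Pi\phi_0,\phi_0^j]}{jR^{2j}}.
\]
Fej\'er means do not increase the supremum norm, so for every $J\ge2$
\begin{equation}\label{3.14}
\|\phi-B_n\|_\infty\ge\Big|\sum_{j=2}^J(1-j/J)\,a_j\Big|.
\end{equation}

{\it Step 2: inner products.} By rotational symmetry, functions of the
form $z^jh(z^n)$ with different $j$ modulo $n$ are orthogonal. Let
$h_1,h_2$ be analytic and bounded by an absolute constant in $D(1,3)$, with
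$h_1(0)=h_2(0)=0$. For $|j|\le M$, the substitution $x=z^n$ gives
\begin{align*}
[z^jh_1(z^n),z^jh_2(z^n)]&=\frac n\pi\int_{D(1,2)}|x|^{2j/n}
\Big(h_1'+\frac{jh_1}{nx}\Big)\overline{\Big(h_2'+\frac{jh_2}{nx}\Big)}\\
&=\frac n\pi\int_{D(1,2)}h_1'\overline{h_2'}+O^*(1).
\end{align*}
The first line with $h_2=1$ shows that $[z^jh_1(z^n),z^j]=O^*(1)$ for
$1\le j\le M$. Since $\Theta'(1)=-1/4$, the mean value property yields
\begin{equation}\label{3.15}
[z^{n+j},z^{n+j}]=4n+O^*(1),\qquad[z^j\Theta(z^n),z^{n+j}]=-n+O^*(1).
\end{equation}
For $1\le j\le N$ we also obtain
\begin{equation}\label{3.16}
\|\phi_0^j-z^j\|=O^*(n^{-1/2}),\qquad
\Big\|\phi_0^j-z^j-\frac jnz^j\Theta(z^n)\Big\|=O^*(n^{-3/2}).
\end{equation}

{\it Step 3: the projection $\Pi\phi_0$.} On $\T$ let
$\vartheta:=s/\bar s$. Write $z\bar\vartheta=y_++y_-$, where $y_+$
contains the positive powers of $z$ and $y_-$ the remaining ones. Put
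$g:=\vartheta y_-=\sum_jg_jz^j$. Then $z-g=\vartheta y_+$, so there are
expansions
\[
g=s\sum_{k\ge0}\lambda_kz^{-k},\qquad
z-g=\frac1{\bar s}\sum_{k\ge1}\mu_kz^k .
\]
These functions continue analytically to $1/\varrho\le|z|\le\varrho$, where
they are $O^*(1)$. Thus $g_k$, $\lambda_k$ and $\mu_k$ are
$O^*(\varrho^{-|k|})$, and the terms with $|k|>M$ are negligible. We claim
that
\begin{equation}\label{3.17}
\|\Pi\phi_0-Z\|=O^*(1/n),\qquad
Z:=\frac1n\Big(z\Theta(z^n)+\frac14\sum_{|j|\le M}g_jz^{n+j}\Big).
\end{equation}

By \eqref{3.16}, the function $\phi_0-Z$ is within $O^*(1/n)$ of
$z-(4n)^{-1}\sum_{k\le M}\lambda_kz^{n-k}s$. For $0\le k\le M$, the
derivative of $z^{n-k}s-f^{n-k}=z^{n-k}s\,(1-s^{-k/n})$ is $O^*(1)$ in
$G_0$, and $f^{n-k}\in V$. Hence $\|\Pi(\phi_0-Z)\|=O^*(1/n)$. To prove
\eqref{3.17}, it remains to show that $[Z,v]=O^*(1/n)$ for every
$v=P\circ f=\sum v_kz^k\in V$ with $\|v\|=1$.

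Since $D_1\subset G_0$, we have $\sum k|v_k|^2\le1$. Thus $|v|\le n$ for
$|z|\le1-1/n$, and $|P|\le n$ on the disk of radius $1-Cn^{-1}\log N$ about
$0$. By the maximum principle, $|P(\xi)|=O^*(n|\xi|^n)$ for $|\xi|\ge1$.
Cauchy's estimate on $|z|=\varrho$ now gives $v_k=O^*(n\varrho^{n-k})$, so
the part of $v$ with $k>3n/2$ has negligible norm. By Step 2,
\begin{align*}
[v,Z]&=-v_{n+1}+\sum_{|j|\le M}\bar g_jv_{n+j}+O^*(1/n)\\
&=-\sum_{k=1}^M\bar\mu_k\int_\T\frac{v}{z^{n+k}s}\,\frac{|dz|}{2\pi}+O^*(1/n).
\end{align*}
For $1\le k\le M$ we have $z^{-n-k}s^{-1}=f^{-n-k-1}zf'+O^*(1/n)$ on $\T$,
and
\[
\int_\T vf^{-n-k-1}f'\,dz=\int_{f(\T)}P(\xi)\,\xi^{-n-k-1}\,d\xi=0 .
\]
Therefore $[v,Z]=O^*(1/n)$, and \eqref{3.17} follows.

{\it Step 4: the coefficients.} In the definition of $a_j$, $2\le j\le N$,
we may replace $\phi_0^j$ by $\phi_0^j-z^j$ with negligible error. Then
\eqref{3.15}--\eqref{3.17} give
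\begin{equation}\label{3.18}
a_j=-\frac{g_j}{4n}+O^*(n^{-3/2}),\qquad2\le j\le N.
\end{equation}
Let $\vartheta_1:=(1-z)/|1-z|$. Its Fourier coefficients are
$\hat\vartheta_1(k)=1/(\pi(1/2-k))$. Since
$|\vartheta-\vartheta_1|\le2/(N|s|^2)$, we have
$\|\vartheta-\vartheta_1\|_{L^2(\T)}=O(N^{-1/2})$. For $j\ge1$, the identity
$z-g=\vartheta y_+$ and the Cauchy--Schwarz inequality give
\begin{align*}
g_{j+1}&=-\sum_{k\ge0}\hat\vartheta(j-k)\overline{\hat\vartheta(-k)}\\
&=-\frac1{\pi^2}\sum_{k\ge0}\frac1{(k+\frac12-j)(k+\frac12)}+O(N^{-1/2})\\
&=\frac1{\pi^2j}\sum_{k=1}^j\frac1{k-\frac12}+O(N^{-1/2}).
\end{align*}
The main term is at least $\log j/(\pi^2j)$. We take
$J=\lfloor\sqrt N\rfloor$ in \eqref{3.14} and use \eqref{3.18} to get
\[
n\,\|\phi-B_n\|_\infty\ge c\log^2N-C-CN^Cn^{-1/2}.
\]
For a sufficiently small $\alpha$, the right side is at least a constant
multiple of $\log^2n$.\db

\subsection{Proofs of the results from Section 2}

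\noindent{\bf Proof of Theorem \ref{thm2.1}.} We return to the notation
fixed at the beginning of Section 3.1. By Theorem \ref{thm1.1}, the first
inequality in \eqref{2.1} follows from the Jackson type estimate
\begin{equation}\label{3.19}
E_n(\phi)\le C\omega_n .
\end{equation}
Estimates of this kind for quasidisks go back to Belyi (see \cite{ABD}).
We give a short proof. By \eqref{3.1}, the oscillation of $\phi$ on
$D(z,M\rho(z))$, $z\in L$, is at most $C(M)\omega_n$. By duality, it is
enough to show that $|\int\phi\,d\mu|\le C\omega_n$ for every measure $\mu$
on $L$ of total variation $1$ that annihilates $\cP_n$.

Put $\hat\mu(\xi):=\int(\xi-t)^{-1}d\mu(t)$. The Cauchy--Pompeiu formula
gives
\begin{equation}\label{3.20}
\int\phi\,d\mu=\frac1{2\pi i}\int_{L_n}\phi\,\hat\mu\,d\xi
-\frac1\pi\int_{1<|\Phi|<1+1/n}\hat\mu\,\bar\partial\phi\,dA .
\end{equation}
Since $N_{z_j}(\xi)\hat\mu(\xi)=\int N_{z_j}(t)(\xi-t)^{-1}d\mu(t)$, we
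have
\[
|\hat\mu(\xi)|\le C\int\frac{|N_{z_j}(t)|}{|\xi-t|}\,d|\mu|(t),\qquad
\xi\in S_j\cap\Omega .
\]
Moreover, for all $t\in L$,
\[
\int_{S_j}\frac{|\nabla\phi(\xi)|}{|\xi-t|}\,dA(\xi)\le C\omega_n,\qquad
\int_{S_j\cap L_n}\frac{|d\xi|}{|\xi-t|}\le C .
\]
For the first bound, let $S_j\subset D(z_j,r)$ with $r\asymp\rho(z_j)$, and
use that $\int_D|\nabla\phi|\le C\diam D\,\diam\phi(D)$ for every disk $D$.
This settles the case $|t-z_j|\ge2r$. Otherwise the integral is at most
\[
C\sum_{k\ge0}\diam\phi(D(t,3r2^{-k}))\le C\sum_{k\ge0}2^{-k/\kappa}\omega_n .
\]
The second bound follows from Koebe's estimate
$|\Psi'(w)|\le Cn\,d(\Psi(w))$ for $|w|=1+1/n$.

As $\sum_j|N_{z_j}|\le C$, the area integral in \eqref{3.20} is at most
$C\omega_n$, and $\int_{L_n}|\hat\mu||d\xi|\le C$. Since
$\hat\mu(\xi)=O(\xi^{-n-2})$ at infinity, we have
$\int_{L_n}\Phi^k\hat\mu\,d\xi=0$ for $|k|\le n$. By Jackson's theorem for
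trigonometric polynomials, $\phi$ is within $C\omega_n$ on $L_n$ of a
linear combination of these powers of $\Phi$. Thus the contour integral is
also at most $C\omega_n$, and \eqref{3.19} is proved.

Now let $F$ be a $K$-quasiconformal map of $\C$ with $F(D_1)=G$, for the
original value of $K$. On $\T$ we have
$\phi\circ\Psi=(\phi\circ F)\circ(F^{-1}\circ\Psi)$. Each factor is the
boundary function of a $K$-quasiconformal self-map of the disk or of its
exterior, so it is H\"older continuous with exponent $1/K$ by Mori's
theorem. Hence $\omega_n\le Cn^{-1/K^2}$.

For sharpness, let $\lambda:=2/(K^2+1)<1$, so that
$\lambda/(2-\lambda)=1/K^2$. Let $G$ be the union of two overlapping disks,
with exterior angles $\lambda\pi$. It is a M\"obius image of a sector of
opening $(2-\lambda)\pi$. Consider the map that raises the modulus to the
power $\sqrt{\lambda(2-\lambda)}$, and multiplies the argument by
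$2-\lambda$ in the upper half-plane and by $\lambda$ in the lower one. It is
$K$-quasiconformal and takes a half-plane onto this sector. So $G$ is a
$K$-quasidisk.

At a corner $z$ we have $\rho_n(z)\asymp n^{-\lambda}$ and
$|\phi(t)-\phi(z)|\asymp|t-z|^{1/(2-\lambda)}$. Suppose that
$E_n(\phi)=O(n^{-\gamma})$ with $1/K^2<\gamma<\lambda$. Expand $\phi$ in
the differences of its best approximants of degrees $2^i$, and apply Lemma
\ref{lem3.2}(b) and Cauchy's estimate to them. For $t\in G$ with
$|t-z|=2^{-k\lambda}$, this gives
\[
2^{-k/K^2}\asymp|\phi(t)-\phi(z)|\le
C\sum_{i\ge0}2^{-i\gamma}\min\big(1,2^{(i-k)\lambda}\big)\le C2^{-k\gamma},
\]
which is false for large $k$.\db

\noindent{\bf Proof of Theorem \ref{thm2.2}.} A piecewise smooth curve
without cusps bounds a quasidisk. For a smooth curve put $\lambda=1$. It is
classical that $\Psi$ is H\"older continuous on $\T$ with every exponent
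less than $\min(1,\lambda)$, and that $\phi$ is H\"older continuous on
$\overline G$ with every exponent less than $\min(1,1/(2-\lambda))$; see
\cite{Ga88} and \cite[Chap. 3]{Po}. Hence $\omega_n=O(n^{-\gamma})$ for
every $\gamma<\min(1,\lambda/(2-\lambda))$. Now apply Theorem
\ref{thm2.1}.\db

\noindent{\bf Proof of Theorem \ref{thm2.3}.} Let $\mathcal U$ be the set
of $2\pi$-periodic $C^1$ functions $r>1$, with the $C^1$ topology. Each
$r\in\mathcal U$ defines a smooth starlike domain
$G_r:=\{se^{i\theta}:0\le s<r(\theta)\}$ with mapping function $\phi_r$.
For $M\in\N$, let $\mathcal U_M$ consist of those $r$ for which, for every
$n$, some minimizer $Q_n=Q_{n,p}$ satisfies
\begin{equation}\label{3.21}
\Big|\phi_r(z)-\int_0^zQ_n^p(t)\,dt\Big|\le M\varepsilon_n,\qquad|z|\le1/2 .
\end{equation}
By Baire's theorem, it suffices to show that each $\mathcal U_M$ is closed
in $\mathcal U$ and has no interior points.

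Suppose that $r_k\in\mathcal U_M$ converge uniformly to $r\in\mathcal U$,
and that the arclength measures of $\partial G_{r_k}$ converge weak* to
$w\,|dz|$ on $\partial G_r$, where $w>0$ is continuous. Then
$\phi_{r_k}\to\phi_r$ locally uniformly, by Carath\'eodory's kernel
theorem, and the $L^p$ norms converge on each finite dimensional space
$\cP_n$. So for every $n$, inequality \eqref{3.21} holds for some $Q_n$
that minimizes $\int_{\partial G_r}|Q|^pw\,|dz|$ among $Q\in\cP_n$ with
$Q(0)=1$. The case $w=1$ shows that $\mathcal U_M$ is closed.

Let $r$ be an interior point of $\mathcal U_M$. Then $\mathcal U_M$
contains $r_k:=r+k^{-1}a(\theta)\sin k\theta$ for large $k$, where
$a\not\equiv0$ is a sufficiently small smooth periodic function that
vanishes on an interval. The preceding paragraph applies with
\[
w=\frac1{2\pi}\int_0^{2\pi}
\left(\frac{r^2+(r'+a\cos x)^2}{r^2+r'^2}\right)^{1/2}dx .
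\]
We have $w=1$ where $a=0$, and $w>1$ elsewhere by strict convexity.

Choose an analytic function $h$ in $G_r$ such that $\log|h|$ solves the
Dirichlet problem with data $\log w$. It is not constant. The functions
\[
F_n:=\frac{Q_n^p\,h}{h(0)\,\phi_r'}\circ\phi_r^{-1}
\]
belong to $H^1(D_R)$, and they satisfy $F_n(0)=1$ and
\[
\int_{|\xi|=R}|F_n||d\xi|=\frac1{|h(0)|}\int_{\partial G_r}|Q_n|^pw\,|dz| .
\]
A smooth domain is a Smirnov domain, so $(h(0)\phi_r'/h)^{1/p}$ is a limit
of polynomials in $L^p(\partial G_r)$ \cite{KL}. By the minimality of
$Q_n$, the upper limit of these integrals is at most $2\pi R$. Every
locally uniform limit of a subsequence of $F_n$ thus has value $1$ at the
origin and mean modulus at most $1$ on circles, so it equals $1$. Hence
$Q_n^p\to h(0)\phi_r'/h$ in $G_r$. But \eqref{3.21} gives
$Q_n^p\to\phi_r'$ near the origin. This makes $h$ constant, which is a
contradiction.\db

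\end{document}
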